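\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
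\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Hodge morphisms and products of hyperk\"ahler manifolds]{Hodge morphisms, Kuga--Satake varieties, and products of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Varesco showed that, for two hyperk\"ahler manifolds satisfying the Kuga--Satake Hodge conjecture, a Hodge similarity between the transcendental lattices becomes algebraic after composition with the Lefschetz isomorphism. We prove this for every Hodge morphism. If the two manifolds $X$ and $X'$ are of $\mathrm{K3}^{[n]}$-type or of generalized Kummer type, the same hypothesis yields the Hodge conjecture in all degrees for all products $X^a\times X'^b$. Using the Hodge conjecture for CM abelian varieties, we then treat products with any number of factors, outside one exceptional class of transcendental lattices. In particular, we obtain the generalized Hodge conjecture for every product of manifolds of generalized Kummer type without real multiplication.
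\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Hodge morphisms between transcendental lattices}
Let $X$ and $X'$ be projective hyperk\"ahler manifolds with rational transcendental lattices $T(X)$ and $T(X')$. According to the Hodge conjecture, every Hodge morphism $\psi\colon T(X')\to T(X)$ should be induced by an algebraic cycle. A non-zero $\psi$ is an isomorphism, and it identifies the two Beauville--Bogomolov forms up to a totally real element $a$ of the field $\End_\Hdg(T(X))$. One calls $\psi$ an isometry if $a=1$ and a similarity if $a\in\Q$.

Varesco \cite{Var} observed that a similarity induces an isomorphism of even Clifford algebras. He deduced that, if the Kuga--Satake correspondences of $X$ and $X'$ are algebraic, then so is the composition of any Hodge similarity with the Lefschetz isomorphism. For $X=X'$, this covers real multiplication by a quadratic field. It does not cover a cubic field, whose only similarities are rational scalars. Our first result removes the condition on $a$.

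\begin{thm}[Theorem \ref{thm:morphisms}]\label{intro:morphisms}
Let $X$ and $X'$ be hyperk\"ahler manifolds, of any dimensions and deformation types, which satisfy the Kuga--Satake Hodge conjecture. Let $2n=\dim X$, and let $h$ be an ample class on $X$. Then
\[
T(X')\xrightarrow{\ \psi\ }T(X)\xrightarrow{\ h^{2n-2}\cup\bullet\ }H^{4n-2}(X,\Q)
\]
is algebraic for every Hodge morphism $\psi$. If $X$ satisfies the Lefschetz standard conjecture in degree two, then $\psi$ itself is algebraic.
\end{thm}

The reason is that, over $\C$, every Hodge isomorphism is a linear combination of isometries commuting with the Hodge group. Each of these induces a complex linear combination of homomorphisms between the Kuga--Satake varieties.

\subsection{Products of hyperk\"ahler manifolds}
There can be Hodge classes linking $X$ and $X'$ even when $T(X)$ and $T(X')$ are not isomorphic. We show that homomorphisms of Kuga--Satake varieties account for these too. Below, K3 surfaces count as manifolds of $\mathrm{K3}^{[1]}$-type, and the integer $n$ may vary from one factor to another.

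\begin{thm}[Theorem \ref{thm:HC}(a)]\label{intro:two}
Let each of $X$ and $X'$ be of $\mathrm{K3}^{[n]}$-type or of generalized Kummer type. If both satisfy the Kuga--Satake Hodge conjecture, then the Hodge conjecture holds for every product of copies of $X$, $X'$, and their Kuga--Satake varieties.
\end{thm}

The conclusion contains the hypothesis, so the two are equivalent. It follows that two deformation equivalent manifolds as in Theorem \ref{intro:two} have isomorphic homological motives exactly when their transcendental lattices are isomorphic as Hodge structures, see Corollary \ref{cor:motives}.

For three or more factors we use the following result, from a recent preprint \cite{OAcm}:
\begin{equation}\tag{CM}
\text{The Hodge conjecture holds for all complex CM abelian varieties.}
\end{equation}
Let $E=\End_\Hdg(T(X))$, and let $F\subseteq E$ be its maximal totally real subfield. We call $T(X)$ \emph{exceptional} if $F\neq\Q$ and $\dim_FT(X)=4$. For reasons of dimension, this never happens for generalized Kummer type, nor for $\mathrm{K3}^{[n]}$-type with $n\geq2$ and Picard number at most two.

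\begin{thm}[Theorems \ref{thm:HC}(b) and \ref{thm:GHC}]\label{intro:many}
Let $X_1,\dots,X_r$ be manifolds of $\mathrm{K3}^{[n]}$-type or of generalized Kummer type which satisfy the Kuga--Satake Hodge conjecture, and let $Y=X_1\times\dots\times X_r$.
\begin{enumerate}
\item If no $T(X_i)$ is exceptional, then the Hodge conjecture holds for $Y$.
\item Suppose that each field $\End_\Hdg(T(X_i))$ is $\Q$, or imaginary quadratic, or of degree $\dim T(X_i)$. Then the generalized Hodge conjecture holds for $Y$.
\end{enumerate}
\end{thm}

Theorems \ref{intro:morphisms} and \ref{intro:two} do not depend on (CM).

\subsection{Manifolds of generalized Kummer type}
For this deformation type, the Kuga--Satake Hodge conjecture is a theorem of Voisin \cite{Voi}, building on work of Markman and O'Grady. Varesco applied his theorem to two such manifolds with Hodge similar transcendental lattices. We obtain the following, where real multiplication means that $E$ is totally real and different from $\Q$.

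\begin{thm}[Theorem \ref{thm:Kummer}]\label{intro:Kummer}
The Hodge conjecture holds for every product of hyperk\"ahler manifolds of generalized Kummer type. If no factor has real multiplication, the generalized Hodge conjecture holds as well.
\end{thm}

\subsection{Earlier work and remaining questions}
The Hodge conjecture for the powers of a single manifold of generalized Kummer type is due to Floccari and Fu \cite{FF1} and to Wen and Wen \cite{WW}, see also \cite{FF2}. These papers build on \cite{Flo}, and we use their description of the motive. Kuga--Satake varieties in the presence of real multiplication were described by van Geemen \cite{vG} and Schlickewei \cite{Sch}. Our comparison of Hodge groups is of the kind made by Moonen and Zarhin \cite{MZ}. The passage to the generalized Hodge conjecture follows the domination method of Grothendieck and Abdulali, see \cite{Abd}.

The closest results concern K3 surfaces. The preprint \cite{OAquad} shows that the Kuga--Satake Hodge conjecture for one K3 surface implies the Hodge conjecture and its generalized form for the powers of that surface. The preprints \cite{OAks} and \cite{OAprod} announce the Kuga--Satake Hodge conjecture for all K3 surfaces and the Hodge conjecture for all their products. Our proofs use none of these three. The first assertion of Theorem \ref{intro:Kummer} could also be approached through \cite{OAprod} and the associated K3 surfaces of \cite{Flo}.

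The theorems above go beyond these statements in two respects. First, they apply to transcendental lattices which do not come from K3 surfaces, such as the $22$-dimensional lattices of $\mathrm{K3}^{[n]}$-type manifolds of Picard number one. Second, they give the generalized Hodge conjecture for products with distinct factors.

We do not remove the Kuga--Satake hypothesis. In particular, the unconditional algebraicity of Hodge similarities for $\mathrm{K3}^{[n]}$-type manifolds of Picard number one, with $n\geq 2$, is not settled here.

\section{Definitions and conventions}\label{sec:def}

Varieties are smooth, projective, and defined over $\C$. Cohomology has rational coefficients unless otherwise indicated, and we mostly omit Tate twists. A linear map from a subspace of $H^i(Y)$ to $H^j(Z)$ is \emph{algebraic} if it is the restriction of the action of a rational algebraic cycle on $Y\times Z$.

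On the complexification of a rational Hodge structure, let $w$ be the operator which acts as $(p-q)/2$ in type $(p,q)$. The $\Aut(\C)$-conjugates of $w$ generate the complexified Lie algebra of the Hodge group.

Let $X$ be a hyperk\"ahler manifold of dimension $2n$. It satisfies the \emph{Lefschetz standard conjecture in degree two} if the inverse of $h^{2n-2}\cup\bullet\colon H^2(X)\to H^{4n-2}(X)$ is algebraic. Write $T=T(X)$, and let $q$ be the negative of the Beauville--Bogomolov form on $T$. The Hodge structure $T$ is irreducible, and $E=\End_\Hdg(T)$ is a totally real or a CM field. We view $E$ as a subfield of $\C$ through its action on $T^{2,0}$. The self-adjoint elements of $E$ form the totally real field $F=E\cap\R$, which gives an orthogonal eigenspace decomposition
\[
T_\C=\bigoplus_{\tau\colon F\to\C}T_\tau .
\]
If $E$ is CM, then $T_\tau=W_\sigma\oplus W_{\bar\sigma}$, where $\sigma$ and $\bar\sigma$ are the extensions of $\tau$ to $E$. These two eigenspaces are isotropic and dual to each other.

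By Zarhin's theorem \cite{Zar}, the group of complex points of the Hodge group of $T$ is
\begin{equation}\label{eq:Zarhin}
\prod_\tau\mathrm{SO}(T_\tau)\quad\text{if }E=F,\qquad\qquad \prod_\tau\GL(W_\sigma)\quad\text{if $E$ is CM},
\end{equation}
with one $\sigma$ chosen over each $\tau$. In the first case $\dim T_\tau\geq3$, see \cite{vG}. We denote the Lie algebra of the factor indexed by $\tau$ by $\hh_\tau$. The element $w$ lies in the factor indexed by the inclusion $F\subset\C$.

We work with the full Clifford algebra $C=\Cl(T,q)$. The Lie algebra $\so(T)$ embeds naturally in its even part and acts on $C$ by left multiplication. The element $w$ acts with eigenvalues $\pm\frac12$, and this defines a polarizable Hodge structure of weight one. Let $A(X)$ be an abelian variety with $H^1(A(X))=C$. It is isogenous to the square of the usual Kuga--Satake variety of $T$. Right multiplications are Hodge endomorphisms of $C$. We fix one of the standard polarizations, on which the even Clifford group acts through the spinor norm \cite[Ch.\ 4]{Huy}. Left multiplication $\ell(v)$ by vectors gives an embedding of Hodge structures
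\[
\kappa\colon T\xrightarrow{\ \ell\ }\End(C)\simeq C\otimes C\subset H^2(A(X)^2).
\]

\begin{defn}
The manifold $X$ satisfies the \emph{Kuga--Satake Hodge conjecture} if $\kappa$ is algebraic.
\end{defn}

\begin{rmk}
This agrees with the formulation in \cite{Var}, which uses the maps $x\mapsto vxv_0$ on $\Cl^+(T)$ for a fixed non-isotropic $v_0$. Indeed, in the decomposition $C=\Cl^+(T)\oplus\Cl^+(T)v_0$, the two non-zero blocks of $\ell(v)$ are this map and its multiple by $q(v_0)^{-1}$. Replacing $T$ by $H^2(X)$ changes nothing either, because $\Cl(H^2(X))$ is a free left $C$-module and divisor classes are algebraic.
\end{rmk}

Objects attached to $X'$ or to $X_i$ carry a prime or the index $i$.

\section{Kuga--Satake varieties and Hodge morphisms}\label{sec:KS}

The following proposition replaces the functoriality for similarities proved in \cite{Var}. A single isogeny no longer suffices, and we use a sum of products of homomorphisms instead.

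\begin{prop}\label{prop:functorial}
For every Hodge morphism $\psi\colon T'\to T$, there is an algebraic map $\Psi$ such that the square
\[
\begin{tikzcd}
T' \arrow[r,"\psi"] \arrow[d,hook,"\kappa'"'] & T \arrow[d,hook,"\kappa"]\\
H^2(A(X')^2) \arrow[r,"\Psi"] & H^2(A(X)^2)
\end{tikzcd}
\]
commutes. If $\psi\neq0$, then $A(X)$ and $A(X')$ are isogenous.
\end{prop}

We may assume that $\psi\ne0$. Then $\psi$ is an isomorphism, and it identifies the Hodge groups of $T'$ and $T$. Their common Lie algebra $\hh$ acts on $T$ and $T'$, and hence on $C$ and $C'$.

\begin{lem}\label{lem:span}
The map $\psi$ is a complex linear combination of $\hh$-equivariant isometries $T'_\C\to T_\C$.
\end{lem}
\begin{proof}
There is an element $a\in E^\times$ with $q'(x,y)=q(a\psi x,\psi y)$. Since $q'$ is symmetric, $a$ lies in $F$. Choose square roots $b_\tau$ of the numbers $\tau(a)$, and let $p_\tau$ be the projector onto $T_\tau$. For every family of signs $\epsilon=(\epsilon_\tau)$, the map
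\[
\phi_\epsilon=\sum_\tau\epsilon_\tau b_\tau\,p_\tau\circ\psi
\]
is an $\hh$-equivariant isometry. Summing over all such families gives
\[
\psi=2^{-[F:\Q]}\sum_\epsilon\Big(\sum_\tau\epsilon_\tau b_\tau^{-1}\Big)\phi_\epsilon.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:Clifford}
Let $\phi\colon T'_\C\to T_\C$ be an $\hh$-equivariant isometry. The induced algebra isomorphism $\Cl(\phi)\colon C'_\C\to C_\C$ belongs to $\Hom_\Hdg(C',C)\otimes\C$, and
\[
\ell(\phi v)=\Cl(\phi)\circ\ell'(v)\circ\Cl(\phi)^{-1}\qquad\text{for all }v\in T'_\C.
\]
\end{lem}
\begin{proof}
The formula holds because $\Cl(\phi)$ is multiplicative. The embedding of the orthogonal Lie algebra in the Clifford algebra is natural for isometries. So, for $\xi\in\hh$, the map $\Cl(\phi)$ sends the image of $\xi$ in $C'$ to the image of $\xi$ in $C$. It therefore lies in
\[
\Hom_\hh(C'_\C,C_\C)=\Hom_\hh(C',C)\otimes\C.
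\]
A rational $\hh$-equivariant map commutes with $w\in\hh_\C$, and is thus a Hodge morphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:functorial}]
Consider the $\Q$-linear map
\[
\Hom_\Hdg(C',C)\otimes\Hom_\Hdg(C,C')\longrightarrow\Hom(T',\End(C))
\]
which sends $f\otimes g$ to $v\mapsto f\circ\ell'(v)\circ g$. By Lemma \ref{lem:span} and by Lemma \ref{lem:Clifford}, applied to each $\phi_\epsilon$ and its inverse, $\ell\circ\psi$ lies in the image of the complexified map. As $\ell\circ\psi$ is rational, it lies in the image of the map itself. Thus there are rational Hodge morphisms $f_k$ and $g_k$ with
\[
\ell(\psi v)=\sum_kf_k\circ\ell'(v)\circ g_k .
\]
Under the polarizations, $x\mapsto f_kxg_k$ becomes $f_k\otimes g_k^\dagger\colon C'\otimes C'\to C\otimes C$, where $g_k^\dagger$ is the adjoint of $g_k$. Up to a rational factor, this is the pull-back along a homomorphism $A(X)^2\to A(X')^2$. The corresponding combination of pull-backs is the required $\Psi$.

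Finally, $\Hom_\Hdg(C',C)\otimes\C$ contains an isomorphism. Rational points are Zariski dense in this vector space, so $\Hom_\Hdg(C',C)$ contains one too.
\end{proof}

\section{Hodge morphisms and algebraic classes}\label{sec:alg}

To return from the Kuga--Satake variety to $X$ we use the transpose of $\kappa$, as in \cite{Var}.

\begin{lem}\label{lem:return}
If $X$ satisfies the Kuga--Satake Hodge conjecture, there is an algebraic map $\rho\colon H^2(A(X)^2)\to H^{4n-2}(X)$ such that $\rho(\kappa(v))=h^{2n-2}\cup v$ for all $v\in T$.
\end{lem}
\begin{proof}
Extend $\kappa$ to an algebraic map on $H^2(X)$, and let $\kappa^\vee$ be its transpose. Let $\eta$ be an ample class on $A(X)^2$, put $N=\dim A(X)^2$, and set $\rho_0(x)=\kappa^\vee(\eta^{N-2}\cup x)$. For a generator $\omega$ of $T^{2,0}$, the class $\kappa(\omega)$ is a non-zero holomorphic two-form. The Hodge--Riemann relations give
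\[
\int_X\bar\omega\cup\rho_0(\kappa(\omega))=\int_{A(X)^2}\overline{\kappa(\omega)}\cup\kappa(\omega)\cup\eta^{N-2}\neq0.
\]
Every Hodge morphism $T\to H^2(X)$ has image in $T$. By hard Lefschetz, we get $\rho_0(\kappa(v))=h^{2n-2}\cup ev$ for some $e\in E^\times$. Take $\rho=\rho_0\circ\Psi$, where $\Psi$ is attached to $e^{-1}$ by Proposition \ref{prop:functorial}.
\end{proof}

\begin{thm}\label{thm:morphisms}
Let $X$ and $X'$ satisfy the Kuga--Satake Hodge conjecture, and let $\psi\colon T(X')\to T(X)$ be a Hodge morphism. Then $(h^{2n-2}\cup\bullet)\circ\psi$ is algebraic. If $X$ satisfies the Lefschetz standard conjecture in degree two, then $\psi$ is algebraic.
\end{thm}
\begin{proof}
Proposition \ref{prop:functorial} and Lemma \ref{lem:return} give
\[
(h^{2n-2}\cup\bullet)\circ\psi=\rho\circ\kappa\circ\psi=\rho\circ\Psi\circ\kappa',
\]
and the three maps on the right are algebraic. For the second assertion, compose with the inverse of the Lefschetz isomorphism.
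\end{proof}

In the other direction, the hypothesis propagates along any correspondence which is non-zero on the transcendental lattice.

\begin{cor}\label{cor:converse}
Suppose that $X'$ satisfies the Kuga--Satake Hodge conjecture and that there is a non-zero algebraic map $\varphi\colon T(X)\to T(X')$. Then $X$ satisfies the Kuga--Satake Hodge conjecture.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:functorial} to $\psi=\varphi^{-1}$. It gives $\kappa=\Psi\circ\kappa'\circ\varphi$.
\end{proof}

\section{Products of Kuga--Satake varieties}\label{sec:products}

The deformation types are still arbitrary in this section. For an abelian variety $P$, let $P^{\mathrm{cm}}$ be its largest isogeny factor of CM type.

\begin{thm}\label{thm:abelian}
Let $X_1,\dots,X_r$ be hyperk\"ahler manifolds which satisfy the Kuga--Satake Hodge conjecture and the Lefschetz standard conjecture in degree two. Put $A_i=A(X_i)$.
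\begin{enumerate}
\item[(a)] If the $T_i$ fall into at most two isomorphism classes of Hodge structures, the Hodge conjecture holds for all powers of $A_1\times\dots\times A_r$.
\item[(b)] Suppose that no $T_i$ is exceptional. Let $B$ be a CM abelian variety, possibly zero, and let $P=B\times A_1\times\dots\times A_r$. If the Hodge conjecture holds for all powers of $P^{\mathrm{cm}}$, then it holds for all powers of $P$.
\end{enumerate}
\end{thm}

The assumption on $P^{\mathrm{cm}}$ is provided by (CM). If $B=0$ and at most two of the $E_i$ are CM fields, it already follows from (a).

For an abelian variety $P$, let $H(P)\subseteq\GL(H^1(P,\C))$ be the group of complex points of its Hodge group. This group is connected and contains $-1$. Let $G(P)\supseteq H(P)$ be the subgroup of $\GL(H^1(P,\C))$ fixing all algebraic classes on all powers of $P$. The standard conjectures hold for abelian varieties \cite{Lie}. Hence the homological motives generated by $P$ form a semisimple Tannakian category, and the invariants of $G(P)$ are spanned by algebraic classes, see \cite{And}. We use the following properties.
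\begin{enumerate}
\item[(G1)] The Hodge conjecture holds for all powers of $P$ if and only if $G(P)=H(P)$.
\item[(G2)] The group $G(P)$ commutes with every $H(P)$-equivariant endomorphism of $H^1(P,\C)$, since these are complex combinations of endomorphisms of $P$.
\item[(G3)] For an isogeny factor $P_1$ of $P$, restriction maps $G(P)$ into $G(P_1)$ and maps $H(P)$ onto $H(P_1)$.
\end{enumerate}

We begin with one factor. For K3 surfaces, compare \cite{OAquad} and \cite{Flo}.

\begin{prop}\label{prop:single}
If $X$ satisfies the Kuga--Satake Hodge conjecture and the Lefschetz standard conjecture in degree two, then $G(A(X))=H(A(X))$.
\end{prop}
\begin{proof}
The projector $H^2(X)\to T$ is algebraic, as the complementary projector is given by products of curves and divisors. Compose the map $\rho$ of Lemma \ref{lem:return} with the inverse Lefschetz isomorphism, this projector, and $\kappa$. The result is an algebraic endomorphism of $H^2(A(X)^2)$ with image $\kappa(T)$. So $G(A(X))$, which acts on $\End(C_\C)$ by conjugation, preserves $\ell(T_\C)$.

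Let $g\in G(A(X))$. By (G2), it commutes with right multiplications, so it is the left multiplication by a unit $c\in C_\C$. By (G2) and Lemma \ref{lem:Clifford}, we also have
\begin{equation}\label{eq:fixed}
\Cl(\phi)(c)=c\qquad\text{for every $\hh$-equivariant isometry $\phi$ of $T_\C$.}
\end{equation}
Taking $\phi=-1$ shows that $c$ is even. Since $cT_\C c^{-1}=T_\C$ and $g$ preserves the polarization, $c$ lies in $\mathrm{Spin}(T_\C)$. Let $\bar c$ be its image in $\mathrm{SO}(T_\C)$. By \eqref{eq:fixed} and Lemma \ref{lem:span}, the element $\bar c$ commutes with $E$.

If $E$ is CM, this says that $\bar c$ lies in the group \eqref{eq:Zarhin}. If $E=F$, it says that $\bar c\in\prod_\tau\mathrm O(T_\tau)$. Writing each component as a product of reflections, we see that $c$ is, up to a scalar, a product of vectors each lying in some $T_\tau$. Let $\phi$ be $-1$ on one summand $T_\tau$ and the identity on the others. Then $\Cl(\phi)(c)=\det(\bar c|_{T_\tau})\,c$. By \eqref{eq:fixed}, all these determinants are $1$, and again $\bar c$ lies in \eqref{eq:Zarhin}.

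The group $H(A(X))\subseteq\mathrm{Spin}(T_\C)$ maps onto \eqref{eq:Zarhin} and contains $-1$. Hence it contains $c$.
\end{proof}

To compare different factors, we need the structure of $C_\C$ as a representation. It is the graded tensor product of the algebras $\Cl(T_\tau)$. Its irreducible constituents under $\bigoplus_\tau\hh_\tau$ are therefore those of
\begin{equation}\label{eq:spin}
\bigotimes_\tau S_\tau ,
\end{equation}
where $S_\tau$ is the spin representation of $\so(T_\tau)$, understood in even dimension as the sum of the two half-spin representations. If $E$ is CM, then
\[
S_\tau=\textstyle\bigwedge^\bullet W_\sigma\otimes(\det W_\sigma)^{-1/2}.
\]

In the next two lemmas, $X_1$ and $X_2$ are any two hyperk\"ahler manifolds. We put $H_i=H(A_i)$ and $H=H(A_1\times A_2)$, and we write $\hh$ for the rational Lie algebra of $H$. Characters of $H_i$ are regarded as characters of $H$. If $E_i$ is totally real, $H_i$ has no non-trivial character.

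\begin{lem}\label{lem:characters}
Suppose that $E_1$ and $E_2$ are CM fields.
\begin{enumerate}
\item The character group of $H_i$ is generated by the characters occurring in $C_{i,\C}$.
\item The group of characters common to $H_1$ and $H_2$ is generated by characters occurring in both $C_{1,\C}$ and $C_{2,\C}$. It is trivial if $E_1\cap E_2$ is totally real.
\item If $E_1=E_2$, then $\det W_{1,\sigma}=\det W_{2,\sigma}$ for every $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
A character $\chi$ of $H$ is determined by the function
\[
f_\chi\colon\Aut(\C)\to\Q,\qquad f_\chi(\gamma)=d\chi(\gamma w),
\]
since the conjugates $\gamma w$ generate $\hh_\C$. For $\chi=\det W_{i,\sigma}$, this function is $1$ if $\gamma|_{E_i}=\sigma$, is $-1$ if $\gamma|_{E_i}=\bar\sigma$, and is $0$ otherwise. This proves (3).

The group $H_i$ is the double cover of $\prod_\tau\GL(W_{i,\sigma})$ obtained by extracting a square root of the product of the determinants. So its characters correspond to the functions $f$ on $\Hom(E_i,\C)$ which are odd, in the sense that $f(\bar\sigma)=-f(\sigma)$, and whose values lie all in $\Z$ or all in $\frac12+\Z$. This group is generated by the odd functions with values $\pm\frac12$. All of these occur in \eqref{eq:spin}: take the lowest or the highest exterior power in each factor. This proves (1).

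Put $K=E_1\cap E_2$. If $\chi$ comes from both $H_1$ and $H_2$, then $f_\chi$ is right invariant under $\Aut(\C/E_1)$ and $\Aut(\C/E_2)$. By Galois theory, $f_\chi(\gamma)$ depends only on $\gamma|_K$. If $K$ is totally real, $f_\chi$ vanishes because it is odd. Otherwise $K$ is CM, and $f_\chi$ is an integral combination of odd functions $\Hom(K,\C)\to\{\pm\frac12\}$. Each of these defines a character occurring in both $C_{1,\C}$ and $C_{2,\C}$.
\end{proof}

We say that $T_1$ and $T_2$ are \emph{linked} if they are not isomorphic and some simple non-abelian ideal $\fs$ of $\hh$ acts non-trivially on both.

\begin{lem}\label{lem:linked}
Suppose that $T_1$ and $T_2$ are linked. Then the following hold.
\begin{enumerate}
\item The ideal $\fs$ is unique, and $F_1=F_2$. Call this field $F$.
\item Each $\hh_{i,\tau}$ is $\so_3$, $\so_4$, or $\gl_2$. Moreover $\fs_\C=\bigoplus_\tau\fsl(U_\tau)$, where $\dim U_\tau=2$ and $\fsl(U_\tau)$ is an ideal of both $\hh_{1,\tau}$ and $\hh_{2,\tau}$.
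\item At least one of $T_1$ and $T_2$ has dimension four over $F$.
\item The groups $H_1$ and $H_2$ have no non-trivial character in common.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V_i\subseteq T_{i,\C}$ be the irreducible constituent containing $T_i^{2,0}$. The $\hh_\C$-modules $V_1$ and $V_2$ are not isomorphic, since otherwise $\Hom_\Hdg(T_1,T_2)\otimes\C\neq0$. Suppose that they are isomorphic under the derived algebra of $\hh_\C$. Then they differ by a character, so their determinants must differ. By Lemma \ref{lem:characters}(3), we obtain:
\begin{enumerate}
\item[($*$)] If $E_1$ and $E_2$ are both totally real, or are equal, then $V_1$ and $V_2$ are not isomorphic under the derived algebra.
\end{enumerate}

As the conjugates of $w$ generate $\hh_\C$, there is a simple ideal $\fs_0$ of $\fs_\C$ in which $w$ has a non-zero component $w_0$. The ideal $\fs$ acts faithfully on each $T_i$. So $\fs_0$ is an ideal of the factor $\hh_{i,\tau}$ indexed by the inclusion $F_i\subset\C$.

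Assume that $\fs_0\not\simeq\fsl_2$. For each $i$, it is then the whole derived algebra of this factor. It is either $\so(V_i)$ with $\dim V_i\geq5$, or $\fsl(V_i)$ with $\dim V_i\geq3$. In both cases $w_0$ is the first fundamental coweight, and $V_i$ is the fundamental representation attached to the same node. Hence $V_1\simeq V_2$ under the derived algebra. The marked Dynkin diagrams in the orthogonal and the linear case are different, since the marked node of $\so_6\simeq\fsl_4$ is the middle one. So the fields $E_i$ are both totally real or both CM. In the CM case, the spaces $W_{i,\sigma}$ are pairwise non-isomorphic under the derived algebra, because their dimension is at least three. Thus $\Aut(\C/E_i)$ is the stabilizer of the isomorphism class of $V_i$ under that algebra, and $E_1=E_2$. Either way we contradict ($*$).

Hence $\fs_0\simeq\fsl_2$, and each $\hh_{i,\tau}$ is $\so_3$, $\so_4$, or $\gl_2$. Suppose that a second simple ideal of $\hh_\C$ in which $w$ has a non-zero component acts non-trivially on both $T_{i,\C}$. Then both factors are $\so_4$, and both $V_i$ are the tensor product of the standard representations of these two ideals. This again contradicts ($*$).

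It follows that $\fs$ is unique. As $w$ has a non-zero component in both simple ideals of $\so_4$, it also follows that $\fs_0$ is the only simple ideal of $\fs_\C$ in the factor containing $w$. By conjugation, $\fs_\C$ has exactly one simple ideal in each $\hh_{i,\tau}$. Therefore $F_1$ and $F_2$ both equal the field of definition of $\fs_0$. This proves (1) and (2).

If both factors were $\so_3$, both $V_i$ would be the adjoint representation of $\fs_0$, contrary to ($*$). This proves (3). If both are $\gl_2$, then ($*$) gives $E_1\neq E_2$, so $E_1\cap E_2=F$ and Lemma \ref{lem:characters}(2) gives (4). In the other cases one of the $H_i$ is semisimple, and (4) is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
By Proposition \ref{prop:functorial}, isomorphic Hodge structures $T_i$ give isogenous varieties $A_i$. So we may assume that the $T_i$ are pairwise non-isomorphic. Write $G\supseteq H$ for the two groups attached to the product in question, and put $H_i=H(A_i)$. By Proposition \ref{prop:single} and (G3), the group $G$ acts on $C_{i,\C}$ through $H_i$. By (G1), we have to show that $G=H$.

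\smallskip
(a) The case $r=1$ is Proposition \ref{prop:single}, so let $r=2$. Suppose first that $T_1$ and $T_2$ are not linked. Then $H$ contains the product $H_1^\der\times H_2^\der$ of the derived groups. It is therefore cut out in $H_1\times H_2$ by equations $\chi_1(g_1)=\chi_2(g_2)$, where $\chi_i$ is a character of $H_i$. By Lemma \ref{lem:characters}(2), it suffices to take those equations in which each $\chi_i$ occurs in $C_{i,\C}$. These hold on $G$ by (G2), so $G=H$.

Suppose now that $T_1$ and $T_2$ are linked, and use the notation of Lemma \ref{lem:linked}. If $\hh_{i,\tau}=\so_3$, then $S_{i,\tau}=U_\tau$. Otherwise $S_{i,\tau}=U_\tau\oplus U_{i,\tau}^-$ with $\dim U_{i,\tau}^-=2$, and $H_i$ is the image of
\[
\prod_\tau\big(\SL(U_\tau)\times K_{i,\tau}\big)\longrightarrow\GL\Big(\bigotimes_\tau S_{i,\tau}\Big).
\]
Here $K_{i,\tau}$ is $\SL(U^-_{i,\tau})$ in the case of $\so_4$, and a maximal torus of this group in the case of $\gl_2$. In all cases $R=\bigotimes_\tau U_\tau$ is an $H$-constituent of both $C_{1,\C}$ and $C_{2,\C}$. Let $Q$ be the image of $\prod_\tau\SL(U_\tau)$ in $\GL(R)$. By (G2),
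\[
H\subseteq G\subseteq H_1\times_QH_2 .
\]

We claim that the kernel of $H_i\to Q$ is connected. For $\so_3$ it is trivial. In the other cases, lift an element of the kernel to the product above. Its components in the groups $\SL(U_\tau)$ are signs $\epsilon_\tau$ with $\prod_\tau\epsilon_\tau=1$. The element $(\epsilon_\tau,\epsilon_\tau)_\tau$ of the product acts trivially on $\bigotimes_\tau S_{i,\tau}$. Multiplying by it, we see that the kernel is the image of the connected group $\prod_\tau K_{i,\tau}$. This proves the claim.

Consequently $H_1\times_QH_2$ is connected. By Goursat's lemma, $\hh_\C$ is the fibre product of the Lie algebras of $H_1$ and $H_2$ over a common quotient. By Lemma \ref{lem:linked}(1) and (4), this quotient is $\fs_\C$, the Lie algebra of $Q$. So $H=H_1\times_QH_2$, and $G=H$.

\smallskip
(b) Let $g\in G$. By the assumption on $P^{\mathrm{cm}}$, (G1), and (G3), we can multiply $g$ by an element of $H$ so that it acts trivially on $H^1(P^{\mathrm{cm}},\C)$. This space is the sum of all one-dimensional constituents of $H^1(P,\C)$. By Lemma \ref{lem:characters}(1), we then have $g=(g_i)\in\prod_iH_i^\der$.

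If $T_i$ is linked to no other $T_j$, then $H$ contains the group $H_i^\der$ acting on the $i$-th summand alone. For these indices we may assume $g_i=1$.

For each remaining index, Lemma \ref{lem:linked}(1) and (3) give $F_i=\Q$, since no $T_j$ is exceptional. Then $H_i^\der$ is $\SL_2$ or $\SL_2\times\SL_2$. Under $\hh_\C$, the space $C_{i,\C}$ is a sum of characters and of standard representations of ideals $\fsl_2$, and the centre of $\hh_\C$ acts trivially on these standard representations. Let $\fs_1,\dots,\fs_m$ be the distinct simple ideals of $\hh_\C$ which arise in this way. They act trivially on the summands with unlinked $T_i$. By (G2), the element $g$ acts by one and the same matrix in $\SL_2$ on all copies of the standard representation of a given $\fs_k$. Thus $g$ lies in the image of the homomorphism $\SL_2^m\to H$ integrating $\fs_1\oplus\dots\oplus\fs_m$.
\end{proof}

\begin{rmk}
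The argument for (b) cannot dispense with the restriction on the $T_i$. Suppose that $F\neq\Q$ and that three lattices $T_{12},T_{23},T_{31}$ satisfy $(T_{ij})_\tau=U_{i,\tau}\otimes U_{j,\tau}$, with independent groups $\SL(U_{i,\tau})$. Choose signs $\epsilon_\tau$, not all equal to $1$, with product $1$. Let them act on the spaces $U_{1,\tau}$ in the Clifford algebra of $T_{12}$ only. This preserves the three Kuga--Satake embeddings and commutes with all homomorphisms, but it moves the invariant tensors in $T_{12}\otimes T_{23}\otimes T_{31}$.
\end{rmk}

\section{Applications}\label{sec:app}

We now specialize to $\mathrm{K3}^{[n]}$-type and generalized Kummer type. The Lefschetz standard conjecture in degree two holds for both, by Charles and Markman \cite{CM} and by Foster \cite{Fos}.

Let $P$ be an abelian variety. For a variety $Y$, let $H^*(Y)_P\subseteq H^*(Y)$ be the span of the images of all algebraic maps $H^j(P^k)\to H^*(Y)$. This is a subring which contains the algebraic classes and is stable under algebraic correspondences. We say that $P$ \emph{spans} $Y$ if $H^*(Y)_P=H^*(Y)$. This property passes to products. If $P$ spans $Y$, the Hodge conjecture for all powers of $P$ implies it for $Y$, since Hodge classes lift along surjections of polarizable Hodge structures.

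\begin{lem}\label{lem:spans}
Let $X$ be of $\mathrm{K3}^{[n]}$-type or of generalized Kummer type, and assume the Kuga--Satake Hodge conjecture for $X$. Then $A(X)$ spans $X$.
\end{lem}
\begin{proof}
For generalized Kummer type, the homological motive of $X$ belongs to the tensor category generated by the motive of its third intermediate Jacobian $J$. This is proved in \cite{FF1} and \cite{WW}, see also \cite[Thms.\ 1.1 and 1.3]{FF2}. By O'Grady \cite{OG}, $J$ is an isogeny factor of a power of $A(X)$. This settles the first case.

Let $X$ be of $\mathrm{K3}^{[n]}$-type. By Lemma \ref{lem:return}, the ring $H^*(X)_{A(X)}$ contains $H^{4n-2}(X)\oplus H^{4n}(X)$. This suffices for $n=1$, so let $n\geq2$.

We use the following result of Markman \cite{Mar20}, which also underlies \cite{CM}. There is a moduli space $M$ of stable sheaves on a K3 surface $S$, with Mukai vector $v$ of square $2n-2$, and a parallel transport $H^*(M)\simeq H^*(X)$ with the following property. Let $\mathcal E$ be the relative $\mathcal{E}xt^1$ sheaf on $M\times M$ of the possibly twisted universal family, and let
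\[
\theta=\mathrm{ch}(\mathcal E)\exp\big(-c_1(\mathcal E)/(2n-2)\big).
\]
Then the components of $\theta$ of degree less than $4n$ are transported to algebraic classes on $X\times X$.

Write the Mukai vector of the universal family as $u=\sum_ju_j$, with $u_j\in H^*(S)\otimes H^{2j}(M)$. Then $u_0=v$. After multiplying $u$ by the exponential of a class in $H^2(M)$, we may assume that $u_1\in v^\perp\otimes H^2(M)$. The class $u_1$ then induces Mukai's isomorphism $v^\perp\simeq H^2(M)$. By Grothendieck--Riemann--Roch, in degrees less than $4n$ we have
\[
\theta=\sum_{i,j}(-1)^i(p_1^*u_i,p_2^*u_j),
\]
where the brackets denote the Mukai pairing on $H^*(S)$.

Fix $j\leq n$, so that $2j+2<4n$. The term $(0,j)$ sends the class of a point to $(v,u_j)$. The term $(1,j)$ maps $H^{4n-2}(M)$ onto $\{(x,u_j)\mid x\in v^\perp\}$. Since $H^*(S)=\Q v\oplus v^\perp$, the transports of all K\"unneth factors of $u_j$ lie in $H^*(X)_{A(X)}$. The K\"unneth factors of $u$ generate the ring $H^*(M)$ by \cite{Mar02}. Thus $H^*(X)_{A(X)}$ contains all classes of degree at most $2n$, and hard Lefschetz gives the others.
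\end{proof}

\begin{thm}\label{thm:HC}
Let $X_1,\dots,X_r$ be manifolds of $\mathrm{K3}^{[n]}$-type or of generalized Kummer type which satisfy the Kuga--Satake Hodge conjecture. Let $Y$ be a product of copies of the $X_i$ and of the $A(X_i)$.
\begin{enumerate}
\item[(a)] If the $T(X_i)$ fall into at most two isomorphism classes, the Hodge conjecture holds for $Y$.
\item[(b)] If no $T(X_i)$ is exceptional, the Hodge conjecture holds for $Y\times B$, for every CM abelian variety $B$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:spans}, the abelian variety $\prod_iA(X_i)$ spans $Y$, and $B\times\prod_iA(X_i)$ spans $Y\times B$. Now apply Theorem \ref{thm:abelian}, together with (CM) in case (b).
\end{proof}

\begin{cor}\label{cor:motives}
Let $X$ and $X'$ be deformation equivalent manifolds as in Theorem \ref{thm:HC}. Their rational homological motives are isomorphic if and only if $T(X)$ and $T(X')$ are isomorphic Hodge structures.
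\end{cor}
\begin{proof}
The condition is clearly necessary. Conversely, Lemma \ref{lem:span} provides an $\hh$-equivariant isometry $T'_\C\to T_\C$. Extend it to an isometry $\phi\colon H^2(X',\C)\to H^2(X,\C)$. Let $p\colon H^*(X')\to H^*(X)$ be a parallel transport. Composing $\phi$ with the reflection in an ample class if necessary, we may assume that $\phi p^{-1}$ has determinant one on $H^2(X,\C)$.

By Looijenga--Lunts and Verbitsky \cite{LL}, the Lie algebra $\so(H^2(X))$ acts on $H^*(X)$, compatibly with parallel transport, and its element $w$ induces the Hodge decomposition in all degrees. Lift $\phi p^{-1}$ to $\mathrm{Spin}(H^2(X,\C))$ and compose with $p$. This gives a graded $\hh$-equivariant isomorphism $H^*(X',\C)\to H^*(X,\C)$. As in the proof of Proposition \ref{prop:functorial}, there is then a rational one, which is an isomorphism of Hodge structures. By Theorem \ref{thm:HC}(a), both this isomorphism and its inverse are algebraic.
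\end{proof}

We turn to the generalized Hodge conjecture. For a variety $Y$, it states that a sub-Hodge structure $V\subseteq H^k(Y)$ whose twist $V(c)$ is effective is supported on a closed subset of codimension $c$.

\begin{thm}\label{thm:GHC}
Let the $X_i$ and $Y$ be as in Theorem \ref{thm:HC}. Suppose that, for each $i$, either $F_i=\Q$ or $\dim_{E_i}T_i=1$. Then the generalized Hodge conjecture holds for $Y$.
\end{thm}
\begin{proof}
No $T_i$ is exceptional, so Theorem \ref{thm:HC}(b) applies. Put $P=\prod_iA(X_i)$, and let $L$ be its Mumford--Tate group. Let $V\subseteq H^k(Y)$ be irreducible, with $V(c)$ effective. By Lemma \ref{lem:spans}, it is a representation of $L$. We first embed $V(c)$ in the cohomology of degree $d=k-2c$ of an abelian variety.

Call an irreducible $L_\C$-constituent of $H^1(P,\C)^{\otimes l}$ \emph{full} if each of its $\Aut(\C)$-conjugates has non-zero components of types $(l,0)$ and $(0,l)$. Highest weights and lowest weights both add in a Cartan product. Choosing a Borel subgroup for which $w$ is dominant, we see that Cartan products of full representations are full.

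Every fundamental representation of the derived algebra of $L_\C$ is the restriction of a full one. Indeed, each simple ideal acts non-trivially on some $T_{i,\C}$ with $F_i=\Q$, and there are two cases.
\begin{itemize}
\item If $E_i$ is imaginary quadratic, take $\bigwedge^jW_\sigma\otimes(\det W_\sigma)^{-1/2}\subseteq C_{i,\C}$ for $0<j<\dim W_\sigma$.
\item If $E_i=\Q$, take the spin or half-spin representations in $C_{i,\C}$, and the spaces $\bigwedge^jT_{i,\C}$ for $0<j<\frac12\dim T_i$. The latter embed in $\End(C_{i,\C})\simeq C_{i,\C}^{\otimes2}$ by left multiplication.
\end{itemize}
Both lists are stable under conjugation. The operator $w$ has both eigenvalues $\pm\frac12$ on their members with $l=1$, and both eigenvalues $\pm1$ on those with $l=2$. So all of them are full.

An irreducible constituent of $V_\C$ can therefore be written as $U\otimes\chi$, where $U\subseteq H^1(P,\C)^{\otimes l}$ is full and $\chi$ is a character of $L_\C$. Since $U$ is full and $V(c)$ is effective, every conjugate of $\chi$ has a Hodge type $(p,q)$ with $p,q\geq c$. Let $V_\chi$ be the irreducible rational representation of $L$ whose complexification contains $\chi$. Then $V_\chi(c)$ is an effective polarizable Hodge structure of CM type, of weight $d-l$. Every such Hodge structure embeds, without a twist, in the cohomology of a CM abelian variety $B$, see \cite{Abd}. As $V$ is irreducible, we conclude that $V(c)$ embeds in $H^d(Z)$, where $Z=P^l\times B$. Enlarging $B$, we may assume that $\dim Z\geq d$.

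By hard Lefschetz and semisimplicity, there is a Hodge morphism $H^{2\dim Z-d}(Z)\to H^k(Y)$ with image $V$. It is algebraic by Theorem \ref{thm:HC}(b). Let $Z_0\subseteq Z$ be a smooth linear section of dimension $d$. By weak Lefschetz, the Gysin map $H^d(Z_0)\to H^{2\dim Z-d}(Z)$ is surjective. Hence $V$ is the image of $H^d(Z_0)$ under a cycle of codimension $d+c$ on $Z_0\times Y$. This cycle has dimension $\dim Y-c$, and $V$ is supported on the projection of its support to $Y$.
\end{proof}

\begin{thm}\label{thm:Kummer}
Let $Y$ be a product of hyperk\"ahler manifolds of generalized Kummer type, of arbitrary dimensions. Then $Y$ satisfies the Hodge conjecture. If no factor has real multiplication, $Y$ satisfies the generalized Hodge conjecture.
\end{thm}
\begin{proof}
Each factor satisfies the Kuga--Satake Hodge conjecture by \cite{Voi}. Its transcendental lattice has dimension at most six, so it is not exceptional. The first assertion thus follows from Theorem \ref{thm:HC}(b).

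A CM field acting on a rational vector space of dimension at most six is either quadratic or has degree equal to that dimension. So the second assertion follows from Theorem \ref{thm:GHC}.
\end{proof}

\begin{rmk}
The first assertion uses (CM) only when at least three pairwise non-isomorphic transcendental lattices with CM endomorphism field occur among the factors. In particular, for any two manifolds $X$ and $X'$ of generalized Kummer type, all Hodge morphisms $H^i(X')\to H^j(X)$ are algebraic, independently of (CM).
\end{rmk}

\end{document}
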